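\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathpazo,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lg}{\mathfrak g}
\newcommand{\La}{\mathfrak a}
\newcommand{\Lu}{\mathfrak u}
\newcommand{\Ll}{\mathfrak l}
\newcommand{\Lf}{\mathfrak f}
\newcommand{\hU}{\widehat U}
\newcommand{\hu}{\widehat{\mathfrak u}}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
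\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vect}{Vect}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Invariant measures for smooth actions of higher-rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a semisimple real algebraic group whose simple factors have real rank at least $2$. We prove that every ergodic invariant probability measure for a $C^\infty$ action of $\Gamma$ on a closed manifold is homogeneous: the action is measurably conjugate to an action by translations on a double coset space of a Lie group. For volume, this answers Zimmer's classification question in the measurable category.

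The proof combines two techniques. First, almost equivariant maps are shown to be close to equivariant ones, which produces the symmetries of the measure in the neutral directions. Second, a measure rigidity argument based on formal charts produces the symmetries in the remaining directions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Margulis' superrigidity theorem describes the linear representations of a lattice $\Gamma$ in a higher-rank semisimple Lie group $G$. The Zimmer program asks for a description of the smooth actions of $\Gamma$ on closed manifolds. Its first part is Zimmer's conjecture, which says that actions in small dimensions are isometric. For actions not assumed to preserve a volume, Brown, Fisher and Hurtado \cite{BFH,BFH2} obtained the conjectured bound when $G$ is split. An, Brown and Zhang \cite{ABZ} obtained it for many non-split groups, by applying cocycle superrigidity and measure rigidity on the suspension space. For volume-preserving $C^\infty$ actions, the conjecture has since been proved by Lee and Miller \cite{LM}.

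In higher dimensions there are volume-preserving actions that are not isometric, and the problem is to classify them. The basic examples are the following.

\begin{definition}
Let $H$ be a second countable Lie group, possibly disconnected, $\Lambda\subset H$ a lattice, $\rho:\Gamma\to H$ a homomorphism, and $C\subset H$ a compact subgroup centralizing $\rho(\Gamma)$. Then $\Gamma$ acts by translations on $C\backslash H/\Lambda$ and preserves the Haar probability. A probability-preserving action of $\Gamma$ is \emph{homogeneous} if it is measurably conjugate to such an action.
\end{definition}

Zimmer asked in his ICM address \cite{Z3} whether algebraic examples account for all ergodic volume-preserving actions. The measurable form of his question is as follows.

\begin{question}[Zimmer]\label{Q:Zimmer}
Is every ergodic volume-preserving $C^\infty$ action of $\Gamma$ on a closed manifold homogeneous?
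\end{question}

\begin{remark}
\begin{itemize}
\item[(1)] Finite orbits, ergodic isometric actions, and actions by automorphisms of nilmanifolds are homogeneous. For the last of these, $H$ is a semidirect product of $\Gamma$ with a nilpotent group.
\item[(2)] The blow-ups of Katok and Lewis \cite{KL} show that the conjugacy cannot be a homeomorphism in general.
\end{itemize}
\end{remark}

Smooth actions have been classified under hyperbolicity assumptions; see for example \cite{BRHW,DSVX}. Brown and Lee \cite{BL}, adapting work of Katok and Rodriguez Hertz \cite{KRH}, proved homogeneity of measures of positive entropy for lattices in $\mathrm{SL}(n,\R)$ acting on $n$-manifolds. The closest earlier result is due to Rodriguez Hertz and Wang \cite{RHW}. They show that a \emph{real-analytic} action preserving an ergodic volume is analytically conjugate to an algebraic one on an open set of full volume, and they report that a longer version of their work classifies all invariant measures of real-analytic actions. Their starting point is that the formal coordinates given by cocycle superrigidity can be made convergent. The analogous linearization statement is false for $C^\infty$ actions, even at a fixed point \cite{CG}.

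We treat arbitrary $C^\infty$ actions and arbitrary invariant measures.

\begin{theorem}\label{T:main}
Let $G$ be the group of real points of a simply connected semisimple real algebraic group, all of whose simple factors have real rank at least $2$. Let $\Gamma\subset G$ be a lattice, $M$ be a closed manifold, and $\alpha:\Gamma\to\Diff^\infty(M)$ be an action. Then for every ergodic $\alpha$-invariant Borel probability measure $m$, the action on $(M,m)$ is homogeneous.
\end{theorem}

Thus Question \ref{Q:Zimmer} has a positive answer. There is no assumption on the dimension, the entropy or the Lyapunov exponents. The proof also gives the following dichotomy.

\begin{corollary}\label{C:entropy}
In the setting of Theorem \ref{T:main}, one of the following holds:
\begin{itemize}
\item[(1)] $h_m(\alpha(\gamma))>0$ for some $\gamma\in\Gamma$;
\item[(2)] the action on $(M,m)$ is measurably conjugate to an action by translations on a homogeneous space of a compact Lie group.
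\end{itemize}
In particular, if $\Gamma$ has finite index in $\mathrm{SL}(n,\Z)$, $n\ge3$, then $m$ is finitely supported or \textup{(1)} holds.
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(1)] A lattice in a connected linear group with the same Lie algebra lifts to a lattice in $G$, so the results apply to its actions as well.
\item[(2)] Our conjugacy is only measurable. We do not prove that it is smooth on an open set, as it is in the analytic setting of \cite{RHW}.
\end{itemize}
\end{remark}

\subsection{Outline of new arguments}

After passing to a compact extension $Y$ of $(M,m)$, the derivative cocycle is given by a representation $V$ of $G$, and the action is linear in a measurable family of formal charts. We construct a Lie group of measure-preserving transformations of $Y$ and prove that it is transitive.

\subsubsection{Cocycle superrigidity}
No element of $G$ contracts the fixed subspace $V^G$, so stable manifold theory says nothing about these directions. We prove instead that an almost equivariant map from $Y$ to a $\Gamma$-manifold is close to an equivariant one, with a linear estimate in $L^q$ for small $q>0$ (Theorem \ref{T:stable}). This is a measurable relative of Stowe's theorem on fixed points \cite{St}. Cocycle superrigidity solves the linearized equation. The set on which linearization fails is repaired by a majority vote, using property (T) in a way related to \cite{LS,Ku}. It follows that the centralizer $Z$ of the action on $Y$ is a Lie group, and that equivariant maps can be deformed along $V^G$.

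\subsubsection{Measure rigidity}
The formal charts determine actual charts on stable manifolds, which are non-stationary normal forms in the sense of \cite{KSa,Me}. As in \cite{KSp,RHW}, ergodicity of Weyl chamber walls makes the changes of coordinates constant. We obtain nilpotent groups of translations along stable manifolds, and show that they generate an action of a Lie group $L$ (Theorem \ref{T:L}). The use of commutator relations for this purpose is modelled on \cite{SV,DSVX}. Finally, a drift argument in the spirit of Benoist and Quint \cite{BQ} shows that the measure has no directions other than those of $L$ and $V^G$ (Proposition \ref{P:drift}). Transitivity then follows from the area formula.

\section{Preliminaries}

Throughout, $G$ and $\Gamma$ are as in Theorem \ref{T:main}. Maps are measurable, and identities between them hold almost everywhere. The letter $K$ denotes constants which may change from line to line.

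\subsection{Structure of semisimple Lie groups}

Let $\Lg=\Lie(G)$, let $A=\exp\La$ be a maximal connected $\R$-split torus, and write $\lambda(a)=\lambda(\log a)$ for $\lambda\in\La^*$. A \emph{$G$-module} is a finite-dimensional real representation $V$, with weight spaces $V_\lambda$. We give it an inner product for which the adjoint of $\mathbf x\in\Lg$ is minus its image under a Cartan involution acting by $-1$ on $\La$. A \emph{ray} is a set $\chi=\R_+\lambda$ with $\lambda\ne0$. Put
$$V_\chi=\bigoplus_{\lambda\in\chi}V_\lambda,\qquad V_a=\bigoplus_{\lambda(a)<0}V_\lambda\quad(a\in A),$$
and let $G_\chi$, $G_a$ be the connected subgroups with Lie algebras $\Lg_\chi$, $\Lg_a$. Call $a\in A$ \emph{full} if it has a nontrivial component in every simple factor. The rank assumption has the following consequences.
\begin{itemize}
\item[(G1)] For every $\lambda$, the root spaces $\Lg_\beta$ with $\beta\notin\R\lambda$ generate $\Lg$ (see \cite[proof of Lemma 3.4]{ABZ}).
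\item[(G2)] For every $\lambda$, there is a full $a$ with $\lambda(a)=0$.
\item[(G3)] If $a$ is full and $\kappa,\kappa'\in C_c^\infty(G)$, then $\|\pi(\kappa)\pi(a^n)\pi(\kappa')\|$ decays exponentially in $|n|$, uniformly over unitary representations $\pi$ without invariant vectors (see \cite{Oh}). In particular $a$ is ergodic in every ergodic probability-preserving $G$-action.
\end{itemize}

\subsection{Property (T)}

Fix a finite symmetric generating set $S\ni1$ of $\Gamma$. A \emph{$\Gamma$-space} is a standard probability space $(Y,\mu)$ with an \emph{ergodic} measure-preserving action. By property (T) there is $c_0$ such that, for every $\Gamma$-space and $F\in L^2(Y)$,
\begin{equation}\label{E:gap}
\Var F\le c_0\sum_{s\in S}\|F\circ s-F\|_2^2 .
\end{equation}
Applying this to bounded continuous functions, we see that for a continuous action on a Polish space, weak limits of ergodic measures are ergodic (cf.\ \cite{GW}).

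For $q>0$ write $\|f\|_q=(\int|f|^q)^{1/q}$; recall that $\|\cdot\|_q^q$ is subadditive if $q\le 1$. A function, or a family of functions, is \emph{tame} if it is bounded in $L^q$ for some $q>0$. Sums and products of tame functions are tame. Let $\med f$ be the least $t$ with $\mu(f>t)\le\frac12$. The next lemma is a variant of Zimmer's $L^\eps$ estimate for invariant metrics.

\begin{lemma}\label{L:tail}
Given $\ell\ge1$, for every sufficiently small $q>0$ there is $K$ with the following property. If $f,h:Y\to[0,\infty)$ are functions on a $\Gamma$-space and $f(sy)\le\ell f(y)+h(y)$ for all $s\in S$, then
$$\|f\|_q\le K(\med f+\|h\|_q).$$
\end{lemma}

\begin{proof}
Replacing $f$ by $\min(f,R)$ and letting $R\to\infty$, we may assume that $f$ is bounded. Let $F=f^{q/2}$. As $S$ is symmetric,
$$\|F\circ s-F\|_2\le2(\ell^{q/2}-1)\|F\|_2+2\|h^{q/2}\|_2 .$$
Chebyshev's inequality gives $\|F\|_2\le\med F+3\sqrt{\Var F}$. Now apply \eqref{E:gap}. For small $q$, the multiple of $\|F\|_2$ on the right is absorbed on the left.
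\end{proof}

\subsection{Cocycle superrigidity and formal charts}

We use Zimmer's theorem \cite{Z2} in the form proved by Fisher and Margulis.

\begin{theorem}[{\cite[Theorem 1.5]{FM}}]\label{T:FM}
Let $Y$ be a $\Gamma$-space, $J$ be the group of real points of a linear algebraic group, and $\beta:\Gamma\times Y\to J$ be a cocycle with $\log^+\|\beta(s,\cdot)\|\in L^1$ for $s\in S$. Then $\beta$ is cohomologous to $\pi(\gamma)c(\gamma,y)$, where $\pi:G\to J$ is a continuous homomorphism and $c$ takes values in a compact subgroup centralizing $\pi(G)$.
\end{theorem}

\begin{lemma}\label{L:sections}
Let $Y$ be a $\Gamma$-space.
\begin{itemize}
\item[(1)] If $\beta$ is a cocycle into $\Aff(\R^N)$ as in Theorem \ref{T:FM}, there is $u:Y\to\R^N$ with $u(\gamma y)=\beta(\gamma,y)u(y)$.
\item[(2)] An equivariant map from $Y$ to a $G$-module, or to one of its Grassmannians, is constant, and its value is fixed by $G$.
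\end{itemize}
\end{lemma}

\begin{proof}
(1) The fixed set of $\pi(G)$ is a nonempty affine subspace, and the compact group fixes a point in it.

(2) This is Furstenberg's argument for Borel density. Averaging the law of the map over $G/\Gamma$ gives a $G$-invariant probability. By Poincar\'e recurrence it is carried by the fixed points of each unipotent one-parameter subgroup, hence by those of $G$. The same then holds for the law itself, and ergodicity finishes the proof.
\end{proof}

A \emph{$\Gamma$-manifold} is a closed manifold $Q$ with a $C^\infty$ action. We embed $Q$ in a Euclidean space and take differences and distances there. A \emph{formal chart} at $z\in Q$ is an infinite jet of a local diffeomorphism $(V,0)\to(Q,z)$.

\begin{definition}
A \emph{framed map} is an equivariant map $\sigma:Y\to Q$ from a $\Gamma$-space to a $\Gamma$-manifold, together with a $G$-module $V$ and formal charts $\psi_y$ at $\sigma(y)$ such that
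\begin{equation}\label{E:framed}
\gamma\circ\psi_y=\psi_{\gamma y}\circ\gamma\qquad(\gamma\in\Gamma).
\end{equation}
We write $\be_y=D\psi_y(0)$.
\end{definition}

\begin{lemma}\label{L:jets}
Every family of invertible $k$-jets, $k\ge1$, satisfying \eqref{E:framed} extends to a family of formal charts satisfying \eqref{E:framed}. Each Taylor coefficient of $\psi_y^{\pm1}$, in exponential coordinates, is tame.
\end{lemma}

\begin{proof}
Let $\cE^k\to Q$ be the vector bundle of $k$-jets of maps $\phi:(Q,z)\to(V,0)$, with the linear action $\phi\mapsto\gamma\circ\phi\circ\gamma^{-1}$. The inverses of the given jets form an equivariant section $\phi$ of $\sigma^*\cE^k$. Lemma \ref{L:tail} shows that $|\phi|$ and $\|\be\|$ are tame, and the coefficients of $\psi$ are polynomials in those of $\phi$ and $\be$. The lifts of $\phi$ to $\cE^{k+1}$ form an affine bundle whose cocycle has bounded linear part and tame translation part. Lemma \ref{L:sections}(1) gives an equivariant lift. Now use induction on $k$.
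\end{proof}

Let $\psi^k_y:V\to Q$ be the smooth map obtained by composing the Taylor polynomial of degree $k$ of $\exp_{\sigma(y)}^{-1}\circ\psi_y$ with $u\mapsto\exp_{\sigma(y)}(\varphi(|u|)u)$, where $\varphi$ is a fixed bump function equal to $1$ near $0$. Let $|\psi_y|_k$ be $2$ plus the norm of this polynomial. On a bounded set, each derivative of $\psi^k_y$ is bounded by a power of $|\psi_y|_k$.

\subsection{Suspension space}

Let $\|g\|$ be the larger of the operator norms of $g^{\pm1}$ in a faithful $G$-module. Choose a Borel section of $G\to G/\Gamma$, continuous outside a closed null set, whose image $\cD$ contains a bounded open neighborhood $O$ of $1$ and satisfies $\|b\|\le2\|b\gamma\|$ for $b\in\cD$, $\gamma\in\Gamma$. Since the volume of the cusps decays exponentially, $\|b\|$ is tame on $\cD$.

The suspension $X=(G\times Y)/\Gamma$ is an ergodic $G$-space, which we identify with $\cD\times Y$. If $x=(b,y)$, then $gx=(gb\gamma^{-1},\gamma y)$ for some $\gamma=\gamma(g,b)$. Let $g_x$ be the diffeomorphism by which this $\gamma$ acts on $Q$. For a framed map put
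$$\sigma(x)=\sigma(y),\qquad\psi_x=\psi_y\circ b^{-1},\qquad\psi^k_x=\psi^k_y\circ b^{-1},\qquad\tau_k(x)=\|b\|\,|\psi_y|_k .$$
Then $g_x\circ\psi_x=\psi_{gx}\circ g$ as formal maps, and $\tau_k$ is tame. By \cite{LMR} the word length $|\gamma|$ is at most $K(1+\log\|\gamma\|)$. Since $C^j$ norms grow at most exponentially in the word length,
\begin{equation}\label{E:growth}
\|g_x^{\pm1}\|_{C^j}\le(2\|g\|\|b\|)^{K(j)},\qquad\tau_k(gx)\le(\|g\|\tau_k(x))^{K(k)} .
\end{equation}
If $f\ge1$ is tame on $X$, then $\sum_{n\ge0}e^{-n}f\circ a^n$ is tame, and $f(a^nx)=e^{o(n)}$ by the Borel--Cantelli lemma.

\section{Framed maps and homogeneity}

For a $\Gamma$-space $Y$, let $Z$ be the centralizer of $\Gamma$ in the Polish group $\Aut(Y,\mu)$. Our results reduce to the following theorem, whose proof occupies the remaining sections.

\begin{theorem}\label{T:general}
Suppose that the $\Gamma$-space $Y$ admits an injective framed map. Then there are a second countable Lie group $H$, a lattice $\Lambda\subset H$ and a continuous homomorphism $\rho:\Gamma\times Z\to H$ such that $Y$ is $(\Gamma\times Z)$-equivariantly isomorphic to $H/\Lambda$. Moreover, $\Ad\circ\rho|_\Gamma$ extends to a representation of $G$.
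\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:main}]
Theorem \ref{T:FM} gives a $G$-module $V'$ and frames $\bff_z:V'\to T_zM$ with $D\gamma\circ\bff_z=\bff_{\gamma z}\circ\gamma\circ c(\gamma,z)$, where $c$ takes values in a compact linear group $C$ commuting with $G$. Changing the frames and shrinking $C$, we may assume that the skew product $Y=M\times_cC$ is ergodic \cite{Z1}. Then $C\subset Z$ and $C\backslash Y=(M,m)$.

The frames $\be_{(z,c)}=\bff_zc$ satisfy \eqref{E:framed}, so they extend to formal charts $\psi_y$ by Lemma \ref{L:jets}. Let $\Gamma$ act on the bundle $\Hom(V',TM)$ by $\be\mapsto D\gamma\circ\be\circ\gamma^{-1}$, and let $Q=\mathbb P(\Hom(V',TM)\oplus\R)$ be its fiberwise compactification. The map $y\mapsto\be_y\in Q$ is injective and equivariant, and it is framed by
$$V'\oplus\mathrm{End}(V')\ni(v,T)\longmapsto D\psi_y(v)\circ(I+T).$$
Now apply Theorem \ref{T:general}.
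\end{proof}

\begin{proof}[Proof of Corollary \ref{C:entropy}]
Suppose $\Ad\circ\rho|_\Gamma$ is nontrivial. It extends to $G$, and $\Gamma$ contains $\R$-regular elements, so some $\Ad\rho(\gamma)$ has an eigenvalue of modulus greater than $1$. Then $\gamma$ has positive entropy on $H/\Lambda$, and hence on $C\backslash H/\Lambda$, since compact group extensions do not change entropy.

Otherwise $\Gamma$ preserves a Riemannian metric of finite volume on $H/\Lambda$. Its closure in the isometry group is a compact Lie group, which commutes with $C$ and is transitive by ergodicity. This gives (2). Finally, homomorphisms from finite index subgroups of $\mathrm{SL}(n,\Z)$, $n\ge 3$, to compact Lie groups have finite image.
\end{proof}

\section{The superrigidity approach}

\subsection{Stability of equivariant maps}

We consider maps $\sigma:Y\to Q$ in two settings:
\begin{itemize}
\item[(i)] $Q$ is a $\Gamma$-manifold, on which the elements of $S$ are $\ell$-Lipschitz;
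\item[(ii)] $Q=\R^N$, and $\Gamma$ acts on $Y\times Q$ by a linear cocycle whose values on $S\times Y$ have norm at most $\ell$.
\end{itemize}
In (ii), $\gamma\sigma(y)$ means the image of $\sigma(y)$ under the value of the cocycle at $(\gamma,y)$. Put
$$\Delta\sigma(y)=\max_{s\in S}|s\sigma(y)-\sigma(sy)|.$$

\begin{theorem}\label{T:stable}
For every sufficiently small $q>0$ there are $K,\eta_0>0$ such that, if $\|\Delta\sigma\|_q\le\eta_0$, then there is an equivariant $\bar\sigma:Y\to Q$ with
$$\|\bar\sigma-\sigma\|_q\le K\|\Delta\sigma\|_q .$$
The range of $q$ and the constants are uniform over all $\Gamma$-spaces $Y$ and, in \textup{(ii)}, over all cocycles with given $N$ and $\ell$.
\end{theorem}

We first show that errors on a small set can be repaired, however large they are.

\begin{lemma}\label{L:vote}
There are $\delta_0>0$ and $R_0>1$, depending only on $\ell$, such that if $\mu(\Delta\sigma>\eta)\le\delta\le\delta_0$ with $\eta,\delta>0$, then some $\sigma':Y\to Q$ satisfies
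$$\mu(\sigma'\ne\sigma)\le R_0\delta,\qquad\mu(\Delta\sigma'>R_0\eta)\le\delta/2 .$$
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(Y_i,\sigma_i,\eta_i,\delta_i)$ for $R_0=i$, with $\delta_i\to0$. We suppress the index $i$. Put $\sigma^\gamma(y)=\gamma^{-1}\sigma(\gamma y)$, so that $\sigma^\gamma(\gamma'y)=\gamma'\sigma^{\gamma\gamma'}(y)$. Following a word for $\gamma$, we get
\begin{equation}\label{E:word}
\mu(|\sigma-\sigma^\gamma|>|\gamma|\ell^{|\gamma|}\eta)\le|\gamma|\delta .
\end{equation}
Choose $\log(t/\eta)$ uniformly at random in $[\frac14\log i,\frac12\log i]$. For fixed $\gamma$ and $R$, the expected measure of $\{t/R<|\sigma-\sigma^\gamma|\le Rt\}$ is $O(\delta/\log i)$ by \eqref{E:word}. So we can fix $t=t_i$ in this range such that these measures are $o(\delta)$ for all $\gamma$ and $R$.

Write $\gamma\sim_y\gamma'$ if $|\sigma^\gamma(y)-\sigma^{\gamma'}(y)|\le t$. On any fixed finite subset of $\Gamma$, and outside a set of $y$ of measure $o(\delta)$, this is an equivalence relation, and $\gamma\sim_{\gamma''y}\gamma'$ is equivalent to $\gamma\gamma''\sim_y\gamma'\gamma''$. By \eqref{E:word}, along a subsequence the limits
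$$\vartheta(\gamma,\gamma')=\lim\delta^{-1}\mu\{y:\gamma\not\sim_y\gamma'\}$$
exist. They form a right-invariant kernel of conditionally negative type. By the Delorme--Guichardet theorem \cite{BHV}, there are an orthogonal representation $\pi$ and a vector $\zeta$ with $\vartheta(\gamma,\gamma')=\frac12\|\pi(\gamma)^{-1}\zeta-\pi(\gamma')^{-1}\zeta\|^2$.

Let $p$ be the $n$-th convolution power of the uniform measure on $S$. On the set of $\sim_y$-classes in $S^{n+1}$, consider the probability vectors
$$P^s(y)=\sum_\gamma p(\gamma)\mathbf 1_{[\gamma s]}\qquad(s\in S).$$
On the exceptional set we let all $P^s(y)$ be the same point mass. Expanding the square gives
$$\lim\delta^{-1}\int\|P^s-P^1\|_{\ell^2}^2\,d\mu=\|(\pi(s)^{-1}-1)\pi(p)\zeta\|^2 .$$
As $n\to\infty$, $\pi(p)\zeta$ converges to an invariant vector. Given $\theta>0$, fix $n$ so that the right side is less than $\theta$ for all $s$.

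Let $F=\|P^1\|_{\ell^2}$. Then $F=1$ outside a set of measure $O_n(\delta)$, and $F\circ s=\|P^s\|_{\ell^2}$ outside a set of measure $o(\delta)$. So $\int F\to1$, and $\Var F\le c_0|S|\theta\delta$ for large $i$, by \eqref{E:gap}. By Chebyshev's inequality, outside a set of measure $K\theta\delta$, with $K$ independent of $n$,
\begin{equation}\label{E:good}
\|P^s(y)\|_{\ell^2}>0.95,\qquad\|P^s(y)-P^1(y)\|_{\ell^2}<0.1\qquad(s\in S).
\end{equation}
If some class has $P^1(y)$-mass greater than $0.9$, put $\sigma'(y)=\sigma^\gamma(y)$ with $\gamma\in S^n$ in that class, taking $\gamma=1$ when possible. Otherwise put $\sigma'(y)=\sigma(y)$. Then $\mu(\sigma'\ne\sigma)=O_n(\delta)$. Under \eqref{E:good}, each $P^s(y)$ gives mass greater than $0.9$ to one class, and this class does not depend on $s$. Hence $\Delta\sigma'\le\ell t\le\ell\sqrt i\,\eta$ outside a set of measure $K\theta\delta+o(\delta)$. For small $\theta$ and large $i$ this is a contradiction.
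\end{proof}

\begin{proof}[Proof of Theorem \ref{T:stable}]
Take $q$ so small that Lemma \ref{L:tail} applies and $R_0^q<2$. Put $\delta_1=\min(\delta_0,1/(20R_0))$. If $\mu(\Delta\sigma'>\eta)\le\delta_1$, we apply Lemma \ref{L:vote} repeatedly. By Borel--Cantelli the resulting maps stabilize almost everywhere to a map $\sigma''$, and $\mu(\Delta\sigma''>R_0^j\eta)=O(2^{-j})$. Thus, for a constant $R_1$,
\begin{equation}\label{E:heal}
\mu(\sigma''\ne\sigma')\le\tfrac1{10},\qquad\|\Delta\sigma''\|_q\le R_1\eta .
\end{equation}

By iteration and completeness of $L^q$, it is enough to find $K,\eta_0$ such that, whenever $0<\eta=\|\Delta\sigma\|_q\le\eta_0$, there is $\sigma''$ with $\|\Delta\sigma''\|_q\le\eta/2$ and $\|\sigma''-\sigma\|_q\le K\eta$. Suppose that $(Y_i,\sigma_i)$ are counterexamples for $K=i$, with $\eta_i\to0$.

Identify the tangent spaces of $Q$ with $\R^N$ by measurable orthonormal frames. Let $\beta_i(\gamma,y)\in\Aff(\R^N)$ be the $1$-jet at $0$ of
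\begin{equation}\label{E:rescale}
u\longmapsto\eta_i^{-1}\exp^{-1}_{\sigma_i(\gamma y)}\bigl(\gamma\exp_{\sigma_i(y)}(\eta_iu)\bigr)
\end{equation}
if $\gamma\sigma_i(y)$ and $\sigma_i(\gamma y)$ are within a fixed small distance, and the identity otherwise. For fixed $\gamma$, the linear parts of $\beta_i^{\pm1}$ are bounded, and the translation parts are bounded in $L^q$. The difference between \eqref{E:rescale} and $\beta_i$ tends to $0$ in measure, uniformly for bounded $u$. In particular $\beta_i$ satisfies the cocycle identity up to errors tending to $0$ in measure.

The laws of $\omega_i(y)=(\beta_i(\gamma,\gamma'y))_{\gamma,\gamma'}$ on $\Aff(\R^N)^{\Gamma\times\Gamma}$ are tight, and they are ergodic for the shift in $\gamma'$. Pass to a weak limit $\nu$. It is ergodic, and $\beta(\gamma,\omega)=\omega_{\gamma,1}$ is a cocycle over $\nu$ with integrable logarithm. Let $u$ be given by Lemma \ref{L:sections}(1), and put $\theta=1/(4R_1)$. Approximating $u$ in measure, we find a bounded continuous $\tilde u$ with
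$$\nu\{\omega:\max_s|\tilde u(s\omega)-\beta(s,\omega)\tilde u(\omega)|\ge\theta\}<\delta_1 .$$
This set is closed. Hence, for large $i$, the map $\sigma_i'(y)=\exp_{\sigma_i(y)}(\eta_i\tilde u(\omega_i(y)))$ satisfies $\mu(\Delta\sigma'_i>2\theta\eta_i)\le\delta_1$. Now \eqref{E:heal} gives $\sigma_i''$ with $\|\Delta\sigma''_i\|_q\le\eta_i/2$. The function $f=|\sigma_i''-\sigma_i|$ has median at most $\eta_i\sup|\tilde u|$, and
$$f(sy)\le\ell f(y)+\Delta\sigma_i(y)+\Delta\sigma_i''(y).$$
So $\|f\|_q=O(\eta_i)$ by Lemma \ref{L:tail}, a contradiction.
\end{proof}

\subsection{The centralizer}

For the rest of this section let $\iota:Y\to Q$ be an injective framed map, with module $V$ and charts $\psi$. We take $q$ so small that Theorem \ref{T:stable} holds with exponent $q$, and Lemma \ref{L:tail} with exponents $q$ and $2q$, for $Q$ and for the finitely many vector bundles that occur. For equivariant maps $\sigma,\sigma'$, the quantities $\med|\sigma-\sigma'|$, $\|\sigma-\sigma'\|_q$ and $\|\sigma-\sigma'\|_{2q}$ are then comparable.

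\begin{proposition}\label{P:Z}
\begin{itemize}
\item[(1)] Every ergodic self-joining $\nu$ of $Y$ for which $\int|\iota(y)-\iota(y')|^q\,d\nu$ is sufficiently small is carried by the graph of an element of $Z$.
\item[(2)] $Z$ is a Lie group.
\end{itemize}
\end{proposition}

We first prove

\begin{lemma}\label{L:tangent}
Let $Y_i\to Y$ be extensions of $\Gamma$-spaces, and let $\sigma_i\ne\sigma_i'$ be equivariant maps $Y_i\to Q$ whose $L^q$ distances to $\iota$ tend to $0$. Put $r_i=\|\sigma_i'-\sigma_i\|_q$. Then, along a subsequence,
$$\|\sigma'_i-\sigma_i-r_i\,\be v\|_q=o(r_i)\qquad\text{for some }v\in V^G.$$
\end{lemma}

\begin{proof}
Project $(\sigma_i'-\sigma_i)/r_i$ orthogonally to $T_\iota Q$ and apply $\be^{-1}$. The resulting maps $u_i:Y_i\to V$ have tight laws, and $u_i(\gamma y)-\gamma u_i(y)\to0$ in measure. A limit of the laws of $(u_i(\gamma y))_\gamma$ on $V^\Gamma$ is ergodic, and evaluation at $1$ is equivariant for it. By Lemma \ref{L:sections}(2), $u_i\to v\in V^G$ in measure along a subsequence. The normal component of $(\sigma_i'-\sigma_i)/r_i$ tends to $0$ in measure. The bound in $L^{2q}$ now gives convergence in $L^q$.
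\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Z}]
(1) We claim that an equivariant map which is defined on an extension of $Y$ and is close to $\iota$ factors through $Y$. Suppose $\sigma_i'$ are counterexamples tending to $\iota$. Choose equivariant $\sigma_i:Y\to Q$ for which $r_i=\|\sigma_i'-\sigma_i\|_q$ is at most twice its infimum, which is positive. Let $v$ be given by Lemma \ref{L:tangent}, and put $\sigma_i''=\exp_{\sigma_i}(r_iv_i)$, where $v_i$ is the orthogonal projection of $\be v$ to $T_{\sigma_i}Q$. This map is defined on $Y$, and $\|\sigma_i''-\sigma_i'\|_q=o(r_i)$. Hence $\|\Delta\sigma_i''\|_q=o(r_i)$. Theorem \ref{T:stable} gives an equivariant map on $Y$ at distance $o(r_i)$ from $\sigma_i'$, a contradiction. Since $\iota$ is injective, (1) follows by applying the claim to both projections of the joining.

(2) The right-invariant metric $\|\iota z-\iota z'\|_q^q$ induces the topology of $Z$. Small closed balls are complete, since a limit of automorphisms is an endomorphism, which is invertible by (1). Lemma \ref{L:tangent} and compactness of bounded sets in $V^G$ bound, uniformly for small $r$, the cardinality of an $r/2$-separated subset of a ball of radius $r$. So small balls are totally bounded, and $Z$ is locally compact.

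Suppose that nontrivial subgroups $Z_i$ shrink to $1$. Choose $z_i\in Z_i$ for which $r_i=\|\iota z_i-\iota\|_q$ is at least $3/4$ of its supremum over $Z_i$. Since $\be\circ z_i\to\be$, Lemma \ref{L:tangent} gives $\|\iota z_i^2-\iota\|_q/r_i\to2$ along a subsequence, which is impossible. A locally compact group without small subgroups is a Lie group \cite{MZ}.
\end{proof}

\subsection{Deformation along $V^G$}

Let $B$ be a unit cube in $V^G$, with Lebesgue measure; it is a point if $V^G=0$.

\begin{proposition}\label{P:family}
Fix $k\ge1$. For every small $\eps>0$ there is a jointly measurable family of equivariant maps $\sigma_t:Y\to Q$, $t\in B$, with invertible $k$-jets $\psi_{t,y}:(V,0)\to(Q,\sigma_t(y))$ satisfying \eqref{E:framed}, such that:
\begin{itemize}
\item[(1)] As $\eps\to0$, $\sigma_t$ tends to $\iota$ and $\psi_t$ tends to the $k$-jet of $\psi$, in measure and uniformly in $t$. The jets $\psi_t^{\pm1}$ form a tame family.
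\item[(2)] For almost every $(y,t)$, the map $t\mapsto\sigma_t(y)$ is approximately differentiable at $t$, and its derivative has image $\be_{t,y}V^G$, where $\be_{t,y}=D\psi_{t,y}(0)$.
\end{itemize}
\end{proposition}

\begin{proof}
Embed $\cE=\cE^k\oplus\Hom(V^G,TQ)$ in a trivial bundle over $Q$. To each dyadic cube $I\subset B$, with center $t_I$, we attach an equivariant map $\sigma_I$ and an equivariant section $\zeta_I=(\phi_I,\bff_I)$ of $\sigma_I^*\cE$. Start with $\sigma_B=\iota$ and $\zeta_B=(\psi^{-1},\be|_{V^G})$.

Suppose that $I$ has side $2^{-n}$ and $\|\zeta_I\|_q\le2\|\zeta_B\|_q$. Then $\|\zeta_I\|_{2q}=O(1)$ by Lemma \ref{L:tail}. For a child $J$ of $I$, put $\tilde\sigma=\exp_{\sigma_I}(\eps\bff_I(t_J-t_I))$. By equivariance of $\bff_I$ and Taylor's formula, $\Delta\tilde\sigma\le K\eps^24^{-n}\|\bff_I\|^2$. Theorem \ref{T:stable} gives an equivariant $\sigma_J$ with
$$\|\sigma_J-\sigma_I-\eps\bff_I(t_J-t_I)\|_q=O(\eps^24^{-n}).$$
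Project $\zeta_I$ orthogonally to the fiber of $\cE$ over $\sigma_J$. Both the change and the defect $\Delta$ of the new section are at most $K|\sigma_J-\sigma_I||\zeta_I|$, which is $O(\eps2^{-n})$ in $L^q$. Theorem \ref{T:stable} in setting (ii) gives $\zeta_J$ with $\|\zeta_J-\zeta_I\|_q=O(\eps2^{-n})$. For small $\eps$ the induction therefore continues.

Let $\sigma_t$ and $(\phi_t,\bff_t)$ be the limits along the cubes containing $t$. They are within $O(\eps)$ of $\iota$ and $\zeta_B$ in $L^q$. So $\phi_t$ is invertible and $\bff_t$ is injective on an invariant set of positive measure, hence almost everywhere. Put $\psi_t=\phi_t^{-1}$. Then (1) holds, tameness coming from Lemma \ref{L:tail}. By Lemma \ref{L:sections}(2), $\be_t^{-1}\bff_t$ is constant with image $V^G$.

If $I$ is the cube of side $2^{-n}$ containing $t$, summing the estimates above gives
$$\|\sigma_t-\sigma_I-\eps\bff_I(t-t_I)\|_q=O(4^{-n}),\qquad\|\bff_t-\bff_I\|_q=O(2^{-n}).$$
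By Borel--Cantelli, for almost every $(y,t)$ and all $n\ge n_0(y,t)$, these two differences are at most $2^{-3n/2}$ and $2^{-n/2}$ at $y$, and $t$ has distance at least $2^{-5n/4}$ from $\partial I$. Let $t,t'$ both satisfy $n_0(y,\cdot)\le N$, and let $2^{-5(n+1)/4}\le|t-t'|<2^{-5n/4}$ with $n\ge N$. Then $t'\in I$, so
$$\sigma_{t'}(y)-\sigma_t(y)-\eps\bff_t(y)(t'-t)=O(2^{-3n/2})=o(|t'-t|).$$
This proves (2) at the density points of the sets $\{n_0(y,\cdot)\le N\}$.
\end{proof}

\section{The measure rigidity approach}

Throughout this section $Y$ admits an injective framed map.

\subsection{Charts along stable manifolds}

Fix a framed map $\sigma$ and $a\in A$. Put
$$E^k_{x,n}=(a^n_x)^{-1}\circ\psi^k_{a^nx}\circ a^n:V\to Q,$$
where $a^n_x=(a^n)_x$. The maps $\psi^k_{ax}\circ a$ and $a_x\circ\psi_x^k$ have the same $k$-jet at $0$. Write $J^j$ for the $j$-jet. By Taylor's formula and \eqref{E:growth}, if $x=(b,y)$, $j\le k$ and $|a^nv|\le1$, then
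\begin{equation}\label{E:step}
|J^jE^k_{x,n+1}(v)-J^jE^k_{x,n}(v)|\le(e^n\|b\|)^{K_j}\,\tau_k(a^nx)^{K}\,|a^nv|^{k+1-j}.
\end{equation}
The constants depend only on $Q,V,a,j,k$, and \emph{$K_j$ does not depend on $k$}. So, if $k$ is large in terms of $j$, the $j$-jets converge locally uniformly on $V_a$. The same estimate shows that the limit is unchanged if the $\psi^k_x$ are replaced by other maps with the same $k$-jets and tame derivatives. In particular it does not depend on $k$.

The limits define a \emph{formal map along $V_a$}, that is, a power series in the variables transverse to $V_a$ whose coefficients are smooth functions on $V_a$. We denote it by $E_x$. Summing \eqref{E:step}, we get a tame $f$ with
\begin{equation}\label{E:close}
|J^jE_x(v)-J^j\psi^k_x(v)|\le f(x)|v|^{k+1-j}\qquad(v\in V_a,\ |v|\le1).
\end{equation}

\begin{lemma}\label{L:E}
\begin{itemize}
\item[(1)] $g_x\circ E_x=E_{gx}\circ g$ for $g\in AG_a$. The maps defined by $a$ and $a'$ agree along $V_a\cap V_{a'}$.
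\item[(2)] $E_x$ is injective on $V_a$ and has invertible derivative. The set $E_x(V_a)$ consists of all $z\in Q$ for which $|a^n_x(z)-\sigma(a^nx)|\to0$ exponentially.
\item[(3)] There is a conull set such that, if $x,x'$ lie in it, have the same coordinate $b$, and $\sigma(x')\in E_x(V_a)$, then $E_{x'}=E_x\circ p$ for a formal diffeomorphism $p$ along $V_a$. Each $J^jp$ is a polynomial on $V_a$, of degree bounded in terms of $V,a,j$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The elements $g_n=a^nga^{-n}$ are bounded, and $(g_n)_x\circ\psi^k_x$ and $\psi^k_{g_nx}\circ g_n$ have the same $k$-jet. So $g_x\circ E^k_{x,n}$ and $E^k_{gx,n}\circ g$ satisfy an estimate like \eqref{E:step} and have the same limit. For the second claim, write $E_x=(a'^n_x)^{-1}\circ E_{a'^nx}\circ a'^n$ and use \eqref{E:close}.

(2) By \eqref{E:close}, $E_x$ is injective with invertible derivative on a ball of $V_a$ whose inverse radius is tame. Contracting by $a^n$ gives the first assertion and one inclusion.

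Conversely, let $|a_x^n(z)-\sigma(a^nx)|\le e^{-2cn}$ for large $n$. For every $k$ and large $n$ we can write $a^n_x(z)=\psi^k_{a^nx}(u_n)$, where $|u_n|\le e^{-cn}$ and $|u_{n+1}-au_n|\le e^{-ckn}$. If $k$ is large, $v=\lim a^{-n}u_n$ exists and $|u_n-a^nv|=O(e^{-ckn})$. Thus $v\in V_a$, and $z=\lim E^k_{x,n}(v)$ by \eqref{E:growth}.

(3) The two images agree by (2). The limit just used shows that $p=E_x^{-1}\circ E_{x'}$ is continuous on $V_a$, hence smooth. We have $p=a^{-n}\circ p_n\circ a^n$ with $p_n=E_{a^nx}^{-1}\circ E_{a^nx'}$. For fixed $v\in V_a$, every jet of $p_n$ at $a^nv$ is at most $e^{o(n)}$, by \eqref{E:close}. So a derivative of $p$ at $v$ of order $l$ along $V_a$ and order $j$ in arbitrary directions is at most
$$e^{o(n)}\|a^{-n}\|_V\,\|a^n\|_V^j\,\|a^n|_{V_a}\|^l .$$
This tends to $0$ if $l$ is large in terms of $j$.
\end{proof}

\subsection{Translations along stable manifolds}

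Let $\cG$ be the Polish group of measure-preserving transformations of $X$ which preserve the coordinate $b$. The group $G$ acts on it continuously by conjugation, and the fixed subgroup is $Z$, acting on the factor $Y$.

Let $\iota$ be an injective framed map. Let $U_a$ be the group of all $T\in\cG$ for which
\begin{equation}\label{E:U}
E_{Tx}=E_x\circ p_T^{-1},
\end{equation}
with a formal diffeomorphism $p_T$ along $V_a$ that does not depend on $x$. Then $T\mapsto p_T$ is a homomorphism, and $p_{gTg^{-1}}=gp_Tg^{-1}$ for $g\in AG_a$. Put $v(T)=p_T^{-1}(0)$, so that $\iota(Tx)=E_x(v(T))$. Call $v\in V_a$ \emph{admissible} if $(b,E_x(v))$ and $(b,\iota(x))$ have the same law. The set of admissible vectors is closed and $A$-invariant.

\begin{proposition}\label{P:U}
\begin{itemize}
\item[(1)] $U_a$ is a connected, simply connected nilpotent Lie group, continuously included in $\cG$. All jets of $p_T$ depend smoothly on $T$.
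\item[(2)] $v:U_a\to V_a$ is an injective $AG_a$-equivariant immersion.
\item[(3)] Let $\chi$ be a ray with $\chi(a)<0$. Then $U_\chi=\{T:v(T)\in V_\chi\}$ is the connected subgroup of $U_a$ whose weights lie in $\chi$, and $v(U_\chi)$ is the set of admissible vectors of $V_\chi$. The Lie group $U_\chi$ does not depend on $a$.
\end{itemize}
\end{proposition}

\begin{proof}
As $\iota$ is injective, $T$ is determined by $v(T)$. Topologize $U_a$ by the pair $p_T^{\pm1}|_{V_a}$, which lies in a finite-dimensional space by Lemma \ref{L:E}(3). Suppose these pairs converge for a sequence $T_i$. Then $\iota(T_i^{\pm1}x)$ converge almost everywhere, so $T_i$ converges to some $T\in\cG$. By Lusin's theorem $E_{T_ix}\to E_{Tx}$ in measure, with all jets. Hence all jets of $p_{T_i}=E_{T_ix}^{-1}\circ E_x$ converge, and $T\in U_a$.

Thus $U_a$ is a locally compact group of diffeomorphisms of $V_a$, and it acts continuously on the jet bundles of $V$ along $V_a$. By the theorems of Bochner and Montgomery \cite[Chapter V]{MZ}, it is a Lie group and these actions are smooth. The stabilizer of $0$ is trivial, which gives (2). In particular $a$ contracts the Lie algebra, so the identity component is simply connected and nilpotent.

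For $T\in U_a$ put $T_t=a^tTa^{-t}$. As $t\to\infty$, we have $v(T_t^{\pm1})\to0$, so $T_t\to1$ in $\cG$. By \eqref{E:U} the jets of $p_{T_t}^{\pm1}$ at $0$ tend to the identity. These maps are polynomials of bounded degree on $V_a$, so $T_t\to1$ in $U_a$. Hence $U_a$ is connected.

For (3), note that $U_\chi$ is the subgroup fixed by $\exp(\ker\chi)$, and that every $v(T)$ is admissible. Let $v\in V_\chi$ be admissible. The equation $\iota(Tx)=E_x(v)$ defines a measure-preserving map $T$ that preserves $b$. Choose a full $a_0$ with $\chi(a_0)=0$. It commutes with $T$, so $p(x)=E_{Tx}^{-1}\circ E_x$ satisfies $p(a_0x)=a_0p(x)a_0^{-1}$. In a basis of weight vectors, each coefficient of the polynomials $J^jp(x)$ is thus multiplied by a positive constant under $a_0$. By recurrence it is $a_0$-invariant, and by (G3) it is constant. Finally $\iota(x)=E_{Tx}(p(0))$, so $T$ is invertible and lies in $U_\chi$.

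By Lemma \ref{L:E}(1) this description of $U_\chi$ does not depend on $a$. Neither does the Lie group structure, by the closed graph theorem.
\end{proof}

\emph{From now on we fix an injective framed map $\iota:Y\to Q$ for which $\sum_\chi\dim U_\chi$ is as small as possible.} Let $\sigma$ be any framed map on $Y$. Then $(\iota,\sigma)$, with the product charts, is an injective framed map. Its changes of coordinates are products, so its groups $U_\chi$ and $U_a$ inject continuously into those of $\iota$. By minimality they are equal. Therefore
\begin{equation}\label{E:all}
E^\sigma_{Tx}=E^\sigma_x\circ(p^\sigma_T)^{-1}\qquad\text{for every framed $\sigma$ and every }T\in U_a,
\end{equation}
where $p_T^\sigma$ is independent of $x$ and smooth in $T$. Taking $\sigma=\iota\circ z$, we see that $Z$ normalizes $U_a$. This action of $Z$ commutes with that of $AG_a$, and it is continuous because Borel homomorphisms of Polish groups are continuous.

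\subsection{The Lie group generated by the translations}

Let $\Lu_\lambda$ be the weight spaces of the Lie algebras $\Lu_\chi$ of the groups $U_\chi$. Let $\Vect(V)$ be the Lie algebra of formal vector fields at $0\in V$. For a framed map $\sigma$ with module $V^\sigma$, differentiating \eqref{E:all} gives $AG_a$-equivariant homomorphisms
\begin{equation}\label{E:xi}
\Lie(U_a)\to\Vect(V^\sigma),\qquad w\mapsto\xi^\sigma_w=\tfrac d{dt}\big|_{t=0}(p^\sigma_{\exp tw})^{-1}.
\end{equation}
By Proposition \ref{P:U}(2), $w\mapsto\xi^\iota_w(0)$ embeds $\Lu_\lambda$ in $V_\lambda$, where $V=V^\iota$.

\begin{theorem}\label{T:L}
There is a simply connected Lie group $L$, with commuting continuous actions of $G$ and $Z$ by automorphisms, such that:
\begin{itemize}
\item[(1)] Its Lie algebra $\Ll$ satisfies $\Ll_\lambda=\Lu_\lambda$ for $\lambda\ne0$. For every framed $\sigma$, the maps \eqref{E:xi} extend to a $G$-equivariant homomorphism $\xi^\sigma:\Ll\to\Vect(V^\sigma)$.
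\item[(2)] The inclusions $U_a\subset\cG$ extend to a continuous $(G\times Z)$-equivariant homomorphism $L\to\cG$.
\item[(3)] The action of $\Gamma\times Z$ on $Y$ extends to a measure-preserving Borel action of $(\Gamma\times Z)\ltimes L$, and $h(b,y)=(b,(b^{-1}hb)y)$ for $h\in L$.
\end{itemize}
\end{theorem}

Consider the nilpotent subgroups $\hU_a=G_a\ltimes U_a$ and $\hU_\chi=G_\chi\ltimes U_\chi$ of $G\ltimes\cG$. The Lie algebra of $\hU_a$ is the sum of the spaces $\hu_\lambda=\Lg_\lambda\oplus\Lu_\lambda$ with $\lambda(a)<0$. So $[\hu_\lambda,\hu_{\lambda'}]\subset\hu_{\lambda+\lambda'}$ is defined whenever $\lambda,\lambda'$ are nonzero and not negatively proportional. It does not depend on $a$, since it can be computed in the group generated by the two corresponding $\hU_\chi$. Let $\Lf$ be the Lie algebra with generators $\bigoplus_{\lambda\ne0}\hu_\lambda$ and these brackets as relations. It is graded by $\La^*$.

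\begin{lemma}\label{L:algebra}
\begin{itemize}
\item[(1)] $\hu_\lambda$ is spanned by the spaces $[\Lg_\beta,\hu_{\lambda-\beta}]$ with $\beta\notin\R\lambda$.
\item[(2)] $\Lf_\lambda=\hu_\lambda$ for $\lambda\ne0$, and $\Lf_0=\sum_\lambda[\hu_\lambda,\hu_{-\lambda}]$. In particular $\dim\Lf<\infty$.
\item[(3)] $\Lf=\Lg\ltimes\Ll$, where $\Ll$ satisfies Theorem \ref{T:L}(1).
\end{itemize}
\end{lemma}

\begin{proof}
(1) View $\hu_\lambda$ as a subspace of the $G$-module $\Lg\oplus V$. Let $w\in\hu_\lambda$ be orthogonal to these spaces. If $\mathbf x\in\Lg_\beta$ and $\beta\notin\R\lambda$, then $\mathbf x^*w\in\hu_{\lambda-\beta}$, so $|\mathbf x^*w|^2=\langle w,\mathbf x\mathbf x^*w\rangle=0$. By (G1), $w$ is fixed by $G$. As $\lambda\ne0$, we get $w=0$.

(2) For the moment let $\hu_\lambda$ also denote its image in $\Lf$. Suppose $\lambda,\lambda'$ are negatively proportional and $\lambda+\lambda'\ne0$. By (1) and the Jacobi identity, $[\hu_\lambda,\hu_{\lambda'}]$ lies in a sum of spaces $[\hu_\eta,\hu_{\eta'}]$ with $\eta,\eta'\notin\R\lambda$ and $\eta+\eta'=\lambda+\lambda'$. Such $\eta,\eta'$ are linearly independent, so $[\hu_\lambda,\hu_{\lambda'}]\subset\hu_{\lambda+\lambda'}$. Next, $[\hu_\lambda,\hu_{-\lambda}]$ normalizes $\hu_\eta$ for $\eta\notin\R\lambda$ by the Jacobi identity, and then for all $\eta$ by (1). Hence $\sum\hu_\lambda+\sum[\hu_\lambda,\hu_{-\lambda}]$ is stable under bracketing with generators, and equals $\Lf$. Finally, \eqref{E:xi} defines homomorphisms
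\begin{equation}\label{E:rep}
\Lf\to\Lg\ltimes\Vect(V^\sigma).
\end{equation}
For $\sigma=\iota$ the composite $\hu_\lambda\to\Lf\to\Lg\ltimes\Vect(V)$ is injective. So $\hu_\lambda$ embeds in $\Lf$.

(3) The same arguments show that the subalgebra of $\Lf$ generated by the $\Lg_\lambda$, $\lambda\neq 0$, is a perfect central extension of $\Lg$. By Levi's theorem it is $\Lg$. Let $\Ll$ be the kernel of $\Lf\to\Lg$. By \eqref{E:rep} for $\sigma=\iota$, $\La$ acts on $\Lu_\lambda$ by $\lambda$. The restriction of \eqref{E:rep} to $\Ll$ is $\xi^\sigma$.
\end{proof}

Let $F=\widetilde G\ltimes L$ be the simply connected group with Lie algebra $\Lf$, and $F_0$ the connected subgroup with Lie algebra $\Lf_0$. The action of $\widetilde G$ on $L$ factors through $G$, because $G$ is algebraically simply connected. Each $\hU_a$ embeds in $F$, since the kernel is discrete and contracted by $a$. We regard $\hU_a$ as a subgroup of $F\times(G\ltimes\cG)$, diagonally, and let $\cK$ be the group generated by these subgroups. Write $\bar u$ for the $F$-component of $u\in\cK$. Let $Z_0$ be the subgroup of $Z$ centralizing all $U_\chi$. It is closed, so it is a Lie group by Proposition \ref{P:Z}.

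\begin{lemma}\label{L:relations}
For every $N$, a product $u$ of $N$ sufficiently small elements of the groups $\hU_\chi$ with $\bar u=1$ lies in $\{1\}\times Z_0$.
\end{lemma}

\begin{proof}
Let $\cN$ be the group of $d\in\cK$ which normalize every $\hU_\chi$ and have $\bar d\in F_0$. We call $d$ small if $\bar d$ is small.

Let $u\in\hU_{-\chi}$ and $u'\in\hU_\chi$ be small. The weight spaces of $\Lf$ with weights in $\R\chi$ form a subalgebra. Hence
\begin{equation}\label{E:swap}
uu'=u_1'\,d\,u_1
\end{equation}
with small $u'_1\in\hU_\chi$, $u_1\in\hU_{-\chi}$ and small $\bar d\in F_0$; this equation defines $d\in\cK$. We claim that $d\in\cN$.

Given a ray $\eta\ne\pm\chi$, choose $a_0$ with $\chi(a_0)=0$ and $\eta(a_0)<0$. Each of $\hU_{\pm\chi}$ normalizes $\hU_{a_0}$, as one sees inside $\hU_a$ for a suitable $a$ near $a_0$. So $d$ normalizes $\hU_{a_0}$. It acts there as $\bar d$ does, since $\hU_{a_0}$ embeds in $F$. As $\bar d$ preserves weights, $d$ normalizes $\hU_\eta$. By Lemma \ref{L:algebra}(1), $\hU_\chi$ is generated by its intersections with the groups $\langle\hU_\eta,\hU_{\eta'}\rangle$, where $\eta,\eta'\ne\pm\chi$ are linearly independent and $\chi\subset\eta+\eta'$. Each of these groups lies, together with $\hU_\chi$, in some $\hU_a$, and is normalized by $d$. So $d$ again acts on it as $\bar d$ does. Thus $d$ normalizes $\hU_\chi$, and likewise $\hU_{-\chi}$. This proves the claim.

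For $a$ outside the kernels of all nonzero weights of $\Lf$, let $\Omega_a$ be the set of sequences of the form $u_i^+d_iu_i^-$, where $u_i^+\in\hU_{a^{-1}}$, $d_i\in\cN$, $u_i^-\in\hU_a$, and $u_i^\pm,\bar d_i\to1$. Let $a_0$ be a generic point of a wall $\ker\chi$ of the chamber of $a$, with $\chi(a)<0$. Then $\hU_{a^{-1}}=\hU_{a_0^{-1}}\hU_{-\chi}$ and $\hU_a=\hU_\chi\hU_{a_0}$. By \eqref{E:swap}, $\Omega_a$ does not change when $a$ crosses this wall. So $\Omega_a$ is independent of $a$. It is therefore stable under left multiplication by sequences tending to $1$ in any $\hU_\chi$, and contains all finite products of such sequences.

Consequently $u=u^+du^-$ with small factors. If $\bar u=1$, uniqueness of this decomposition near $1\in F$ gives $u^\pm=1$ and $\bar d=1$. Then $u=d$ centralizes every $\hU_\chi$, and hence $G$. Its component in $G$ is the image of $\bar u$, which is trivial. So $u\in\{1\}\times Z_0$.
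\end{proof}

\begin{proof}[Proof of Theorem \ref{T:L}]
Part (1) is Lemma \ref{L:algebra}(3).

Choose a basis of $\Lf$ consisting of vectors $w\in\hu_\lambda$ and brackets $[w,w']$ of such vectors. These are the velocities at $0$ of the $C^1$ curves $\exp(tw)$ and $[\exp(\mathrm{sgn}(t)\sqrt{|t|}\,w),\exp(\sqrt{|t|}\,w')]$. By the inverse function theorem,
\begin{equation}\label{E:Chow}
\parbox{0.8\textwidth}{every $h\in F$ at small distance $r$ from $1$ is a product of a fixed number of elements of the $\hU_\chi$, which have size $O(\sqrt r)$ and depend continuously on $h$.}
\end{equation}
Let $s(h)\in\cK$ be the corresponding product. By Lemma \ref{L:relations}, $s(h)s(h')\in s(hh')Z_0$ for small $h,h'$, and $u\in s(\bar u)Z_0$ for small $u\in\hU_a$. Also $Z_0$ commutes with $\cK$. So the elements $s(h)z$, with $h\in F$ and $z\in Z_0$ small, form a local group homeomorphic to a neighborhood of $1$ in $F\times Z_0$. They generate a locally Euclidean topological group $\cK'$, which is a Lie group \cite{MZ} and contains each $\hU_a$ continuously.

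By the definition of $\Lf$ there is a homomorphism $\Lf\to\Lie(\cK')$. It integrates to a homomorphism $F\to\cK'\to G\ltimes\cG$ which is the identity on every $\hU_a$. Its restriction to $L$ takes values in $\cG$ and is $G$-equivariant. The action of $Z$ on the groups $\hU_a$ extends to $\Lf$, fixing $\Lg$, and the homomorphism is $Z$-equivariant because it is so on generators. This proves (2).

Write the action of $h\in L$ on $X$ as $[g,y]\mapsto[g,T(h)_gy]$, with $T$ jointly measurable. By $G$-equivariance, $T(ghg^{-1})_g$ is almost everywhere independent of $g\in G$. As a function of $h$ it is almost everywhere multiplicative, so it agrees almost everywhere with a continuous homomorphism $L\to\Aut(Y,\mu)$. This homomorphism is $(\Gamma\times Z)$-equivariant. Mackey's point realization theorem gives (3); see \cite[Appendix B]{Z2}.
\end{proof}

\subsection{Taylor expansion of the action}

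The next lemma compensates for the fact that the action of $L$ is only measurable. For a framed map $\sigma$, let $P^k(w,v)$ be the part of degree at most $k$ of the formal time-one flow $\exp(\xi^\sigma_w)(v)$, viewed as a power series in $(w,v)\in\Ll\times V^\sigma$. Its linear part is $v+\xi^\sigma_w(0)$.

\begin{lemma}\label{L:Taylor}
For almost every $y$, the proportion of $w$ in the $r$-ball of $\Ll$ for which
\begin{equation}\label{E:Taylor}
\sup_{|v|\le r}\bigl|\psi^k_{\exp(w)y}(v)-\psi^k_y(P^k(w,v))\bigr|\le r^{k+1/2}
\end{equation}
tends to $1$ as $r=2^{-n}\to0$. This property determines $P^k$ from the $k$-jets of $\psi$.
\end{lemma}

\begin{proof}
We first work on $X$. We claim that for every $k$ the functions
\begin{equation}\label{E:rem}
x\longmapsto r^{-k-1}\sup_{|v|\le r}\bigl|\psi^k_{\exp(w)x}(v)-\psi^k_x(P^k(w,v))\bigr|,\qquad |w|\le r\text{ small},
\end{equation}
form a tame family. For $w\in\Lu_\chi$, take $k$-jets at $0$ in \eqref{E:all}. By \eqref{E:close} we may replace $E^\sigma_x$ there by $\psi_x^{k'}$ with $k'$ large, and Taylor's formula in $(w,v)$ gives the claim. By equivariance it also holds for the images of $\Lu_\chi$ under a bounded subset of $G$.

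For general $w$, \eqref{E:Chow} writes $\exp(w)$ as a product of boundedly many exponentials of such vectors, of size $O(\sqrt r)$. Apply the claim to each factor, with radius $K\sqrt r$ and order $2k+1$, and compose. The total error is $r^{k+1}$ times a tame function, since the factors preserve the measure. The formal flows compose according to the Campbell--Hausdorff formula, because $\xi^\sigma$ is a homomorphism. This proves the claim.

By Theorem \ref{T:L}(3) and equivariance of $P^k$, the difference in \eqref{E:rem} at $((b,y),w,v)$ equals the difference in \eqref{E:Taylor} at $(y,b^{-1}w,b^{-1}v)$. Integrating over $w$ and over $b\in O$, we find that the proportion of $w$ violating \eqref{E:Taylor} has integral $O(r^c)$ over $Y$, for some $c>0$. This is summable over $r=2^{-n}$. Uniqueness holds because a nonzero polynomial of degree at most $k$ cannot be $o(r^k)$ on most of the $r$-ball.
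\end{proof}

\section{Combination of the two approaches}

We keep the minimal framed map $\iota:Y\to Q$, with module $V$. Put $\theta(w)=\xi^\iota_w(0)$, and let $\Ll_1$ be the sum of the nontrivial irreducible submodules of $\Ll$. The equivariant map $\theta$ is injective on the nonzero weight spaces, hence on $\Ll_1$. We have an orthogonal decomposition of $G$-modules
$$V=\theta(\Ll_1)\oplus V^G\oplus W,\qquad\text{and we put}\quad d=\dim\Ll_1+\dim V^G .$$
Fix a full $a\in A$. Write $W=\bigoplus W_l$ with $W_l$ irreducible, let $e^{\lambda_l}>1$ be the largest eigenvalue of $a$ on $W_l$, and fix $\lambda>0$ with $\lambda\le\lambda_l$ for all $l$. Fix $k$ so large that:
\begin{itemize}
\item the estimate \eqref{E:step} with $j=0$ gives convergence of $E^k_{x,n}$ for $a^{-1}$, and for one element of $A$ contracting each nonzero $V_\chi$;
\item $k\lambda\ge K_0+1$, where $K_0$ is the constant of \eqref{E:step} for $a^{-1}$, enlarged so that $a^n_x$ has Lipschitz constant $O(e^{K_0n})$ for $x\in O\times Y$.
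\end{itemize}

Let $(\sigma_t,\psi_t)$ be the family of Proposition \ref{P:family}, which depends on $\eps$. By Lemma \ref{L:jets}, each $\sigma_t$ becomes a framed map. Let $P_t=P^k$ be its polynomial from Lemma \ref{L:Taylor}, with linear part $v+\theta_t(w)$. By the uniqueness in that lemma, $P_t$ is measurable in $t$.

\begin{lemma}\label{L:continuity}
As $\eps\to0$, $\theta_t\to\theta$ on $\Ll_1$, uniformly in $t$.
\end{lemma}

\begin{proposition}\label{P:drift}
For all sufficiently small $\eps$, some set of positive measure in $Y\times B$ is mapped by $(y,t)\mapsto\sigma_t(y)$ into a set of finite $d$-dimensional Hausdorff measure $\cH^d$.
\end{proposition}

We postpone these two proofs and first deduce the main theorem.

\subsection{Proof of Theorem \ref{T:general}}

Fix a small $\eps$. Saturating the image in Proposition \ref{P:drift} by $\Gamma$, we get an invariant Borel set $\Sigma\subset Q$ on which $\cH^d$ is $\sigma$-finite. By ergodicity there is $B'\subset B$ of positive measure with $\sigma_t(y)\in\Sigma$ for almost every $(y,t)\in Y\times B'$.

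For almost every $y$, consider
$$\Psi_y:B\times L\to Q,\qquad\Psi_y(t,h)=\sigma_t(hy).$$
It is almost everywhere approximately differentiable in $t$, by Proposition \ref{P:family}(2), and in $h$, by Lemma \ref{L:Taylor}. The partial derivatives span a space containing $\be_{t,hy}(V^G\oplus\theta_t(\Ll_1))$, which has dimension $d$ by Lemma \ref{L:continuity}. A measurable map with approximate partial derivatives almost everywhere is approximately differentiable almost everywhere, and is Lipschitz on each of countably many sets covering almost all of its domain \cite[3.1.4, 3.1.8]{Fe}. Apply the area formula on $d$-dimensional coordinate slices. It shows that the preimage under $\Psi_y$ of an $\cH^d$-null set is null.

Choose independently $y_1\in Y$ with law $\mu$, $t\in B'$ uniformly, and $h\in L$ with an absolutely continuous law. Put $y=h^{-1}y_1$ and $z=\sigma_t(y_1)$. Then $y,t,h$ are also independent, $y$ has law $\mu$, and $z=\Psi_y(t,h)$. So the law of $(y,z)$ is absolutely continuous with respect to $\mu\times\cH^d|_\Sigma$. Consequently,
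\begin{equation}\label{E:ac}
\text{the conditional law of $y$ given $z$ is absolutely continuous with respect to $\mu$.}
\end{equation}

On the other hand, take two copies $(y_1,t)$ and $(y_1',t')$ that are conditionally independent given $z$. Their joint law is $\Gamma$-invariant. On almost every ergodic component, $t$ and $t'$ are constant, and $(y_1,y_1')$ is an ergodic self-joining of $Y$ with $\sigma_t(y_1)=\sigma_{t'}(y'_1)$. On such a component
$$\int|\iota(y_1)-\iota(y_1')|^q\le\|\sigma_t-\iota\|_q^q+\|\sigma_{t'}-\iota\|_q^q ,$$
which is small. By Proposition \ref{P:Z}(1), $y_1'\in Zy_1$ almost surely. So the conditional law of $y_1$ given $z$ is carried by one $Z$-orbit, and that of $y$ by one orbit of the Lie group
$$H'=(\Gamma\times Z)\ltimes L .$$
By \eqref{E:ac} this orbit has positive $\mu$-measure. It is $\Gamma$-invariant, so it has full measure.

Thus $Y\cong H'/H'_y$, where the stabilizer $H'_y$ is closed. The adjoint action of $\Gamma$ on $\Lie(H')=\Lie(Z)\oplus\Ll$ extends to $G$. By Lemma \ref{L:sections}(2), $\Lie(H'_y)$ is a $G$-submodule independent of $y$. So the identity component $N$ of $H'_y$ is normal in $H'$. We take $H=H'/N$ and $\Lambda=H'_y/N$. \qed

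\subsection{Proof of Lemma \ref{L:continuity}}

Let $E^t$ be the charts of $\sigma_t$ along $V_\chi$. By \eqref{E:step} and Proposition \ref{P:family}(1), $E^t_x\to E_x$ in measure as $\eps\to0$, locally uniformly on $V_\chi$. By \eqref{E:all}, $\sigma_t(Tx)=E^t_x(v_t(T))$ for a smooth $A$-equivariant map $v_t:U_\chi\to V_\chi$.

We claim that $v_t\to v$ uniformly on each ball of $U_\chi$. Otherwise, since $v_t(1)=v(1)$, there are $\eps_i\to0$, $t_i$, and $T_i\to T$ such that $|v_{t_i}(T_i)-v(T_i)|$ equals a positive constant. Along a subsequence $v_{t_i}(T_i)\to v'\ne v(T)$. In the limit $E_x(v')=\iota(Tx)=E_x(v(T))$, which contradicts injectivity.

The smooth maps $v_t\circ\exp$ commute with a linear contraction, so they are polynomials of bounded degree. Hence their linear parts $\theta_t|_{\Lu_\chi}$ converge as well. The $\Lu_\chi$ generate the $G$-module $\Ll_1$, and the lemma follows. \qed

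\subsection{Proof of Proposition \ref{P:drift}}

Assuming that the proposition fails, we will construct an admissible vector in $W$. The first lemma says that this is impossible.

\begin{lemma}\label{L:noW}
The only admissible vector in $W\cap V_{a^{-1}}$ is $0$.
\end{lemma}

\begin{proof}
Let $w\ne0$ be such a vector. Its weights span a pointed cone; let $\chi$ be an extremal ray. Some $a'\in A$ fixes the component $w_\chi\ne0$ and contracts the other components. So $w_\chi=\lim a'^nw$ is admissible, and $w_\chi=v(T)$ for some $T\in U_\chi$ by Proposition \ref{P:U}(3). Conjugating by $A$, we get arbitrarily small $u\in\Lu_\chi\smallsetminus\{0\}$ with $v(\exp u)\in W$. But $v(\exp u)=\theta(u)+O(|u|^2)$ and $\theta(u)\perp W$.
\end{proof}

Let $\mathcal J$ be the suspension of the manifold of $k$-jets of maps $(V,0)\to Q$. The jets $\psi_t$ define a $G$-equivariant map $\hat\psi_t:X\to\mathcal J$, with law $\nu_t$. As $\eps\to0$, $\nu_t$ tends weakly to the law $\nu$ defined by $\psi$, uniformly in $t$. Write $\tau^t$ for the function $\tau_k$ of $\psi_t$, and let $dg$ be the normalized Haar measure on $O$.

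\begin{lemma}\label{L:generic}
There are $c,K>0$, independent of $\eps$, and a set $\Omega_1\subset Y\times B$ of positive measure such that, for $(y,t)\in\Omega_1$:
\begin{itemize}
\item[(1)] $\int_O\tau^t(a^n(g,y))^c\,dg\le K$ for all $n\ge0$;
\item[(2)] as $n\to\infty$, the law of $(g,\hat\psi_t(a^n(g,y)))$ tends weakly to $dg\times\nu_t$, uniformly on $\Omega_1$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\Phi\in L^2(X)$ and smooth compactly supported probability densities $\kappa,\kappa'$ on $G$, put
$$\Phi_n(x)=\iint\kappa(g)\kappa'(g')\Phi(g'a^ngx).$$
By (G3), $\sum_n|\Phi_n-\int\Phi|$ has $L^2$ norm $O(\|\Phi\|_2)$.

By \eqref{E:growth}, $\tau^t(x)^c$ is at most a constant times the $\kappa'$-average of $\tau^t(g'x)^{cK(k)}$. For small $c$, the functions $\Phi=(\tau^t)^{cK(k)}$ are bounded in $L^2$, uniformly in $t$ and $\eps$. Take $\kappa$ bounded below on $OO^{-1}$. Then the integral in (1) is $O(\Phi_n(b,y))$ for every $b\in O$. So (1) holds on a set of measure at least $1/2$ if $K$ is large.

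A compactly supported continuous function on $\mathcal J$ is uniformly approximated by its $\kappa'$-averages. Using countable dense families of such functions and of densities $\kappa$, we obtain the convergence in (2) for almost every $(y,t)$. Egorov's theorem makes it uniform.
\end{proof}

In the next lemma we slide two nearby points along $L$, so as to remove the component of their displacement in $\theta(\Ll_1)$ to order $k$.

\begin{lemma}\label{L:slide}
There is $K$ such that the following holds for small $\eps$. If the conclusion of Proposition \ref{P:drift} fails, then there are arbitrarily small $v\in V^G\oplus W$ with $0<|v|\le K|v_W|$, and points $(y,t),(y',t')\in\Omega_1$ depending on $v$, such that
$$|\psi^k_{t,y}(v)-\sigma_{t'}(y')|\le|v|^k .$$
\end{lemma}

\begin{proof}
Fix a small $\delta>0$, depending only on $\theta$, and take $\eps$ so small that $\|\theta_t-\theta\|\le\delta$ on $\Ll_1$. Call $w\in\Ll$ \emph{$r$-good} for $(y,t)$ if $|w|\le r$, $(\exp(w)y,t)\in\Omega_1$, and \eqref{E:Taylor} holds for $\psi_t$. By Lemma \ref{L:Taylor}, the Lebesgue density theorem on $L$, and Egorov's theorem, there is $\Omega\subset\Omega_1$ of positive measure on which the proportion of $r$-good vectors tends to $1$ uniformly as $r=2^{-n}\to0$. Shrinking $\Omega$, we arrange first that $\psi_{t,y}^{\pm1}$ and $P_t$ are bounded on it, and then that $\be_{t,y}$ and $\theta_t$ oscillate as little as we wish.

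If $(y,t),(y',t')\in\Omega$ have sufficiently close images, write $\sigma_{t'}(y')=\psi^k_{t,y}(u)$ with $u$ small. Suppose that $|u_W|\le|u|/2$ for all such pairs. Fix a frame $\be$ occurring in $\Omega$, and a linear map from the ambient Euclidean space to $V/W$ whose composition with $\be$ is the projection. This map is bi-Lipschitz on every sufficiently small subset of the image of $\Omega$. As $\dim V/W=d$, that image has finite $\cH^d$ measure, contrary to the assumption. So there are pairs with $u$ arbitrarily small and $|u_W|>|u|/2$.

For such a pair put $\Theta=(\psi^k_{t,y})^{-1}\circ\psi^k_{t',y'}$ near $0$, and define
$$\Phi(w,w_1,v)=P_t(w,v)-\Theta\bigl(P_{t'}(w+w_1,0)\bigr),\qquad w\in\Ll,\ w_1\in\Ll_1,\ v\in V^G\oplus W .$$
Then $\Phi(0)=-u$. On a ball whose radius does not depend on the pair, $D\Phi$ is within $O(\delta)$ of the linear map $(w,w_1,v)\mapsto v-\theta(w_1)$, which is invertible in $(w_1,v)$. By the implicit function theorem, for $|w|\le|u|$ the equation $\Phi=0$ has a solution $(w_1(w),v(w))$ which is $O(\delta)$-Lipschitz in $w$ and satisfies
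$$|v-\theta(w_1)-u|=O(\delta|u|).$$
Thus $|v_W|\ge|u|/4$ and $|v|+|w_1|=O(|u|)$, and $w\mapsto w+w_1(w)$ is bi-Lipschitz.

Choose a dyadic $r$, comparable to $|u|$, which bounds $|w|$, $|w+w_1|$ and $|v|$. If $u$ is small, there is $w$ with $|w|\le|u|$ such that $w$ is $r$-good for $(y,t)$ and $w+w_1$ is $r$-good for $(y',t')$. Since $\Phi=0$, \eqref{E:Taylor} gives
$$|\psi^k_{t,\exp(w)y}(v)-\sigma_{t'}(\exp(w+w_1)y')|\le2r^{k+1/2}\le|v|^k .$$
The points $(\exp(w)y,t)$ and $(\exp(w+w_1)y',t')$ are as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:drift}]
Suppose that the conclusion fails for a sequence $\eps_i\to0$. For each $i$ take $v$, $(y,t)$ and $(y',t')$ from Lemma \ref{L:slide}; we suppress the index $i$. Let $v_l$ be the component of $v$ in $W_l$, and let $n$ be the least integer with $\max_le^{n\lambda_l}|v_l|\ge1$. We choose $v$ so small that $n\ge i$ and that the laws in Lemma \ref{L:generic}(2) are within $1/i$ of their limits at time $n$. Since $|v|\le K|v_W|$, we have
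\begin{equation}\label{E:size}
|v|=O(e^{-\lambda n}),\qquad|a^{n-j}gv|=O(e^{-\lambda j})\qquad(0\le j\le n,\ g\in O).
\end{equation}
Along a subsequence $e^{n\lambda_l}v_l\to\bar v_l$, and the $\bar v_l$ are not all zero. Then, uniformly on $O$,
$$a^ngv\longrightarrow w(g):=\sum_l\mathrm{pr}_l(g\bar v_l)\ \in\ W\cap V_{a^{-1}},$$
where $\mathrm{pr}_l$ is the projection to the top eigenspace of $a$ in $W_l$. By irreducibility, the analytic function $w$ on $G$ is not identically zero. So it is nonzero almost everywhere on $O$.

Regard $g\in O$ as random. The points $x_g=a^n(g,y)$ and $x'_g=a^n(g,y')$ have the same coordinate $b_g\in\cD$. Let $E^{k,t}_{x,j}$ be the approximating maps for $\psi_t$ and the element $a^{-1}$, and put
$$z_j=E^{k,t}_{x_g,j}(a^ngv),\qquad0\le j\le n .$$
The points $z_n$ and $\sigma_{t'}(x'_g)$ are the images of $\psi^k_{t,y}(v)$ and $\sigma_{t'}(y')$ under the same diffeomorphism $a^n_{(g,y)}$. By Lemma \ref{L:slide}, \eqref{E:size} and the choice of $k$,
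$$|z_n-\sigma_{t'}(x'_g)|=O(e^{K_0n}|v|^k)=O(e^{-n}).$$
By \eqref{E:step} and \eqref{E:size}, for all $j<n$ larger than a fixed constant,
$$|z_{j+1}-z_j|\le Ke^{-j}\,\tau^t(x_g)^{K}\,\tau^t(a^{-j}x_g)^{K}.$$
By Lemma \ref{L:generic}(1), the last two factors form a tame family of functions of $g$, uniformly in $i$ and $j$. Summing, we get for every $\delta>0$
\begin{equation}\label{E:tight}
\lim_{j\to\infty}\ \limsup_{i\to\infty}\ dg\{g:|z_j-\sigma_{t'}(x'_g)|>\delta\}=0 .
\end{equation}

Let $x=(b,y_0)$ be a random point of $X$, independent of $g$. By Lemma \ref{L:generic}(2) at $(y',t')$, the triple $(g,b_g,\sigma_{t'}(x_g'))$ converges in law to $(g,b,\iota(x))$. For fixed $j$, the point $z_j$ is a function of $\hat\psi_t(x_g)$ and $a^ngv$, and this function is continuous outside a null set of base points in $G/\Gamma$. By Lemma \ref{L:generic}(2) at $(y,t)$, the triple $(g,b_g,z_j)$ therefore converges in law to $(g,b,E^k_{x,j}(w(g)))$.

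Now let $j\to\infty$ and use \eqref{E:tight}. We find that $(g,b,E_x(w(g)))$ and $(g,b,\iota(x))$ have the same law. So $w(g)$ is admissible for almost every $g\in O$. This contradicts Lemma \ref{L:noW}.
\end{proof}

\end{document}
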